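# Quantum Advantage in TFNP against Number-on-Forehead Protocols

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a total search problem on three $N$-bit inputs, with efficiently verifiable solutions, that is solved by three simultaneous quantum messages of $\operatorname{polylog}N$ qubits. Each sender sees one input, and the senders share nothing. Classical randomized protocols need $N^{\Omega(1)}$ bits, even when they interact freely and each player sees two of the three inputs. This extends the two-party separation of Göös, Gur, Jain and Li to the number-on-forehead model, as they proposed. For two parties, it raises their lower bound from $2^{(\log N)^{\Omega(1)}}$ to $N^{1-\varepsilon}$. The proof removes one classical player by an induction over the protocol tree.

## 1 Introduction

A quantum communication advantage is most convincing when the quantum players are weak, the classical players are strong, and the answer is easy to check. Göös, Gur, Jain and Li [GGJL24] met these demands for two parties. Their *Bipartite NullCodeword* problem is a total NP search problem. It has a polylogarithmic protocol in the quantum simultaneous message passing (SMP) model, and it requires $2^{(\log N)^{\Omega(1)}}$ bits of two-way randomized communication.

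They asked whether the advantage survives in the *number-on-forehead* (NOF) model, where each of three players sees two thirds of the input. They expected a three-party version of their problem to give such a separation. The obstacle they identified is that the standard NOF lower bound methods also apply to quantum protocols [LSS09].

We prove this separation for a problem that we call *Tripartite NullCodeword* (TriNC). The quantum protocol does not even need the overlapping views.

**Theorem 1 (Main result).** *Fix $\varepsilon\in(0,1/2]$. For infinitely many $N$ there is an explicit total search problem on inputs $w,x,y\in\{0,1\}^N$ with the following properties.*

1. *Solutions have $\operatorname{polylog}N$ bits and can be verified deterministically in $\operatorname{polylog}N$ time, given oracle access to the inputs.*
2. *It has a $\operatorname{polylog}N$-qubit quantum SMP protocol with error at most $1/N$ on every input. Each sender sees only one of $w,x,y$. There is no shared entanglement or randomness.*
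3. *Every interactive randomized three-party NOF protocol of cost at most $N^{1/250}$ succeeds with probability at most $N^{-1/250}$ on uniformly random inputs.*
4. *If one party holds two of the inputs and another holds the third, every two-way randomized protocol of cost at most $N^{1-\varepsilon}$ succeeds with probability at most $1/N$ on uniformly random inputs.*

Item 3 is the main contribution. To our knowledge, it is the first exponential advantage over interactive NOF protocols for a TFNP problem, and the first obtained with simultaneous quantum messages. Merging two senders recovers the separation of [GGJL24], with the stronger bound of item 4. As in that work, all quantum parties have circuits of size $\operatorname{polylog}N$ with oracle access to their inputs.

We have not optimized the exponent $1/250$. Our code and bias differ from those of [GGJL24], and we make no claim about their folded Reed–Solomon instance.

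| Problem | Quantum u.b. | Classical l.b. | Bound | Total | NP |
|---|---|---|---|---|---|
| Bipartite NullCodeword [GGJL24] | SMP | two-way | $2^{(\log N)^{\Omega(1)}}$ | yes | yes |
| Pelagic Fourier Fishing [ADGG26] | one-way | two-way | $\Omega(N)$ | yes | no |
| Affine variant [ADGG26] | one-way | one-way | $\Omega(N)$ | yes | yes |
| Gavinsky's function [Gav26] | two messages | two-way | $N^{\Omega(1)}$ | yes | no |
| Interleaved Unitary Product [WWY26] | interactive | interactive NOF | $\tilde\Omega(N^{1/32})$ | no | no |
| **TriNC (this work)** | **SMP** | **interactive NOF** | $N^{\Omega(1)}$ | **yes** | **yes** |
| **TriNC (this work)** | **SMP** | two-way | $N^{1-\varepsilon}$ | **yes** | **yes** |

*Table 1: Exponential separations. Every quantum protocol listed has cost at most $\operatorname{polylog}N$.*

### 1.1 Other related work

**Quantum advantage in the NOF model.** Gavinsky and Pudlák [GP08] and Yang and Zhang [YaZ26] proved separations against classical protocols with restricted interaction. The closest work is by Wang, Wu and Yang [WWY26], who gave the first exponential separation against unrestricted three-party protocols. Their quantum players also need to see only one input each. Their problem is a partial Boolean function, and their $O(\log N)$-qubit protocol passes a register back and forth. Their lower bound is a corruption bound. Our result has weaker exponents and concerns a relation, but it gains totality, verifiability and simultaneity.

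**Regularity.** Like [WWY26], we use the methods of Kelley and Meka [KM23], in the graph form developed by Kelley, Lovett and Meka [KLM24] and Abboud et al. [AFKLM24]. Section 5.2 adapts their mixing and decomposition arguments. We include proofs because we need the decomposition to be computed by two of the three players. The new steps are in Sections 5.3 and 5.4.

**The Yamakawa–Zhandry problem.** Our quantum protocol is a version of the algorithm of [YZ24]. We use the low-weight syndrome formulation of decoded quantum interferometry [JSW+25]. Biased inputs come from [GGJL24]. Bostanci, Huang and Vaikuntanathan [BHV26] combined a small bias with multiplicity codes to separate quantum from classical advice. The expansion of these codes is due to Kalev and Ta-Shma [KT22].

## 2 Technical overview

### 2.1 A tripartite Yamakawa–Zhandry problem

The input forbids a small fraction of the symbols at each coordinate of a code. The goal is to find a codeword with no forbidden symbol. Each of $w,x,y$ controls a third of the coordinates and so defines a set of acceptable codewords. The task is therefore to find an element of $S_w\cap S_x\cap S_y$.

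The quantum protocol uses only the limited independence of the coordinates of a random codeword. The lower bound uses only that the three sets are *spread*: any $j$ given codewords are all acceptable with probability at most $\delta^j$, for a tiny $\delta$ and all $j$ up to a large bound.

### 2.2 Classical lower bound

Let Alice see $(w,x)$, Bob see $(w,y)$, and Carol see $(x,y)$. Every candidate solution is valid on a large product set, so we cannot hope to show that each large cylinder intersection errs often. We have to use the protocol tree.

**Simple special case: Carol is silent.** After fixing $w$, we have a two-party protocol. The structure-vs-randomness method shows that it is very unlikely to find many common elements of $S_x$ and $S_y$.

**A potential function.** For a node of the protocol tree, consider the best success probability of a *Carol-free* protocol of cost $M$ on the inputs that reach that node. At the root this is small. At a leaf it is at least the success probability of the original protocol.

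Optimal protocols for two sibling nodes can be run one after the other at their parent. This needs no help from Carol, but it doubles the cost. Our main lemma says that doubling the cost gains almost nothing on any cylinder intersection. The potential therefore barely grows along the tree.

**Why doubling does not help.** Alice and Bob first split their two faces of the cylinder intersection into regular pieces. On each piece, Bob can write down a short list that contains almost everything a longer Carol-free protocol could find.

To see this, suppose the longer protocol often finds elements outside the list. Run it on one pair $(x,y)$ and many independent values of $w$. Regularity lets us treat $x$ and $y$ as independent even after conditioning on all these values. The runs then find too many distinct elements of $S_x\cap S_y$, which contradicts the two-party bound. That bound is exponentially small, so it survives conditioning on Carol's face.

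## 3 Preliminaries

Logarithms are base two. We write $\mu$ for the uniform measure on an input space or a product of input spaces. Expectations over a subset use the uniform distribution on that subset.

### 3.1 Communication complexity

In the quantum SMP model, three senders hold $w$, $x$ and $y$ respectively. Each sends one state to a referee, who sees no input and outputs the answer.

In a NOF protocol, Alice, Bob and Carol have the views given in Section 2.2 and write bits on a blackboard. We assume that the transcript determines the output. For our problem, announcing the output adds only $\operatorname{polylog}N$ bits. Our lower bounds are distributional, so we may fix the random coins.

The inputs reaching a node of the protocol tree form a *cylinder intersection*
$$R=\{(w,x,y):(x,y)\in A_0,\ (w,x)\in B_0,\ (w,y)\in C_0\}.$$

### 3.2 Spread set systems

**Definition 2.** A *set system* over $Z$ assigns a set $S_x\subseteq Z$ to each $x$ in a finite set $\mathcal X$. It is *$(\delta,m)$-spread* if
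$$\Pr_{x\in\mathcal X}[T\subseteq S_x]\le\delta^{|T|}\qquad\text{for all }T\subseteq Z\text{ with }|T|\le m.$$

## 4 The Tripartite NullCodeword problem

### 4.1 Definition of TriNC

Put $\lambda=\varepsilon/3$ and let $n$ be sufficiently large. Let $q$ be the least prime with $q\ge n^{5/\lambda}$, and set
$$s=12n^2,\qquad k=(2s+1)(n+1).$$
Let $D$ be the power of two with $n^2\le q/D<2n^2$. Partition $\mathbb F_q$ into intervals $J_1,\dots,J_D$ of length at most $2n^2$. Fix disjoint sets $I_1,I_2,I_3\subseteq\mathbb F_q$ of size $\lfloor q/3\rfloor$, and let $I$ be their union.

Let $Z$ be the space of polynomials over $\mathbb F_q$ of degree less than $k$. The *multiplicity code* encodes $f\in Z$ as $c(f)=(c_\alpha(f))_{\alpha\in I}$, where
$$c_\alpha(f)=\big(f(\alpha),f'(\alpha),\dots,f^{(n)}(\alpha)\big)\in\Sigma:=\mathbb F_q^n\times\mathbb F_q .$$
We call the first $n$ entries of a symbol its *prefix*.

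**Definition 3 (TriNC).** The input consists of tables $H_\alpha:\mathbb F_q^n\to[D]$ for $\alpha\in I$. A symbol $(a,a')\in\Sigma$ is *forbidden at $\alpha$* if $a'\in J_{H_\alpha(a)}$. The strings $w,x,y$ contain the tables indexed by $I_1,I_2,I_3$, respectively. A solution is a polynomial $f\in Z$ such that, for every $\alpha\in I$, the symbol $c_\alpha(f)$ is not forbidden at $\alpha$.

Each input has $N=\lfloor q/3\rfloor q^n\log D$ bits. Thus $N\le q^{n+2}$ and $\log N=\Theta(n\log n)$. Let $S_w$ be the set of polynomials with no forbidden symbol in $I_1$, and define $S_x,S_y$ likewise. The set of solutions is $S_w\cap S_x\cap S_y$.

### 4.2 A suitable code: Independence and spreadness

**Lemma 4.**

1. *For uniform $f\in Z$, any $2s+1$ of the symbols $c_\alpha(f)$ are independent and uniform.*
2. *Each of the three set systems is $(2^{-n^2/5},m)$-spread for some $m\ge N^{1-2\lambda}$.*

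*Proof.* Item 1 is Hermite interpolation, since $k=(2s+1)(n+1)$ and $q>n$.

For item 2 we follow the expansion argument of [KT22]. Set $\nu=\lfloor q/(12nk)\rfloor$ and $m=\nu^{n-1}$. For large $n$ we have $\nu\ge q^{1-\lambda}$. Hence $\nu^2>q$ and $m\ge N^{1-2\lambda}$.

Fix a nonempty $T\subseteq Z$ with $|T|\le m$, and write
$$P(f,\alpha)=(\alpha,f(\alpha),\dots,f^{(n-1)}(\alpha)).$$
There are at most $qm<\nu^{n+1}$ such points with $f\in T$ and $\alpha\in\mathbb F_q$. So some nonzero polynomial $Q_0(Y,Y_0,\dots,Y_{n-1})$ with individual degrees below $\nu$ vanishes on all of them. The univariate polynomial $Q_0[f]=Q_0(Y,f,\dots,f^{(n-1)})$ has degree at most $\nu nk\le q/12$. It is therefore identically zero for each $f\in T$.

Define $Q_{i+1}=\partial Q_i/\partial Y_{j_i}$, where $j_i$ is the largest index such that $Y_{j_i}$ occurs in $Q_i$. All individual degrees are below $q$, so this sequence ends in a nonzero polynomial in $Y$ alone.

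For $f\in T$, let $i$ be the first index with $Q_{i+1}[f]\not\equiv0$. For all but $q/12$ values of $\alpha$, the point $P=P(f,\alpha)$ satisfies $Q_{i+1}(P)\ne0$. We claim that such a point determines $f$.

First, it determines $i$, as the first index with $Q_{i+1}(P)\neq0$. Next, differentiate the identity $Q_i[f]\equiv0$ a total of $l\ge1$ times. This expresses $Q_{i+1}(P)f^{(j_i+l)}(\alpha)$ in terms of $\alpha$ and lower derivatives of $f$ at $\alpha$. So $P$ determines all derivatives of $f$ at $\alpha$. Since $k\le q$, it determines $f$.

It follows that, within each $I_j$, the polynomials in $T$ use at least
$$(\lfloor q/3\rfloor-q/12)|T|\ge q|T|/5$$
distinct pairs of a coordinate and a prefix. For all of $T$ to be acceptable, each corresponding table entry must avoid at least one of its $D$ values. The entries are independent, so this has probability at most $(1-1/D)^{q|T|/5}\le2^{-n^2|T|/5}$. ∎

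### 4.3 Quantum SMP easiness of TriNC

**Theorem 5.** *TriNC has a quantum SMP protocol with $O(qn\log q)$ qubits and error at most $(q+1)2^{-s}$ on every input. In particular, TriNC is total.*

For each of their tables, a sender transmits the state
$$|\phi_\alpha\rangle=q^{-n/2}\sum_{a\in\mathbb F_q^n}|a\rangle\otimes\frac1{\sqrt{q-|J_{H_\alpha(a)}|}}\sum_{a'\notin J_{H_\alpha(a)}}|a'\rangle .$$
The referee projects the product of these states onto Fourier weight at most $s$. It then restricts each remaining character to the code and measures. Appendix A gives the details and the proof.

## 5 Classical lower bound for TriNC

We prove a lower bound for arbitrary spread systems.

**Theorem 6.** *Let $d$ be a sufficiently large even integer. Consider three $(\delta,m)$-spread systems over $Z$, indexed by $\mathcal W,\mathcal X,\mathcal Y$, where*
$$|Z|\le2^d,\qquad\delta\le d^{-100},\qquad m\ge d^{100}.$$
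*On uniform inputs, every NOF protocol of cost at most $d/2$ outputs an element of $S_w\cap S_x\cap S_y$ with probability at most $2/d$.*

### 5.1 Lower bound for two-party protocols

This subsection applies the density-restoring method of [GPW20, WYZ23, GGJL24] to spread systems. Here $\delta$, $m$ and the positive integer $r$ are arbitrary. Put $\tau=2\delta$.

A *state* is a pair $(U,T)$ such that $U\subseteq\mathcal X$ is nonempty, $|T|\le m$, and $T\subseteq S_x$ for every $x\in U$. It is *settled* if
$$\Pr_{x\in U}[T'\subseteq S_x]\le\tau^{|T'|}$$
whenever $T'\cap T=\emptyset$ and $|T\cup T'|\le m$. Its *excess* is $\operatorname{ex}(U,T)=\log(\tau^{|T|}/\mu(U))$. Spreadness gives $\mu(U)\le\delta^{|T|}$, and therefore
$$|T|\le\operatorname{ex}(U,T).\tag{1}$$

**Lemma 7 (Settling).** *Given a state $(U,T_0)$, we can partition $U$ into sets $U_i$ that form settled states $(U_i,T_i)$ with $T_i\supseteq T_0$. Apart from exceptional parts covering at most a $2^{-r}$ fraction of $U$, every part satisfies*
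$$\operatorname{ex}(U_i,T_i)\le\operatorname{ex}(U,T_0)+r.$$

*Proof.* Let $U'$ be the set not yet assigned to a part. Choose an inclusion-maximal $T\supseteq T_0$ with $|T|\le m$ and
$$\Pr_{x\in U'}[T\subseteq S_x]\ge\tau^{|T\setminus T_0|}.$$
The next part is $\{x\in U':T\subseteq S_x\}$. Maximality makes it settled. Its excess is at most $\operatorname{ex}(U,T_0)+\log(\mu(U)/\mu(U'))$. Declare it exceptional if $\mu(U')<2^{-r}\mu(U)$. ∎

For each $U$ with $\mu(U)\ge2^{-r}$, fix such a partition of $(U,\emptyset)$. Define $\Lambda_U(x)=T_i$ when $x$ lies in a non-exceptional part $U_i$. In all other cases, including when $\mu(U)<2^{-r}$, put $\Lambda_U(x)=\emptyset$.

By (1), $|\Lambda_U(x)|\le2r$. If $\mu(U)\ge2^{-r}$ and $m>2r$, then for every $z\in Z$,
$$\Pr_{x\in U}[z\in S_x\setminus\Lambda_U(x)]\le\tau+2^{-r}.\tag{2}$$
We use the same notation for subsets of $\mathcal W$ and $\mathcal Y$. Also, $\Lambda_{\mathcal Y}$ is always empty, because spreadness forces $T=\emptyset$ in the first step of the proof.

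Call a two-party protocol *sound* if its transcript determines a set $O(x,y)$ that is always contained in $S_x\cap S_y$.

**Lemma 8 (Few new common elements).** *Let $\ell=2r(K+1)$ and $\zeta=6\delta\ell(K+1)$. Suppose that $2\ell\le m$ and $\zeta\le1$. For every sound protocol of cost at most $K$, every rectangle $U\times V$, and every integer $j\ge1$,*
$$\mu\{(x,y)\in U\times V:|O(x,y)\setminus\Lambda_V(y)|\ge j\}\le3\zeta\,4^{-j}\mu(U\times V)+(2K+2)2^{-r}.$$

*Proof.* We may assume $\mu(U),\mu(V)\ge2^{-r}$. Draw $(x,y)$ uniformly from $U\times V$. We follow the protocol while maintaining a state $(U',T)$ for Alice and a state $(V',T')$ for Bob.

First Bob settles $(V,\emptyset)$ and passes to the part containing $y$. Call the resulting list $\Lambda$. Then Alice settles $(U,\emptyset)$. After each protocol bit, the speaker restricts their set according to that bit and settles again.

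We abort, keeping the previous states, if a part is exceptional or a bit has conditional probability below $2^{-r}$. This happens with probability at most $(2K+2)2^{-r}$. In a run that does not abort, $\Lambda=\Lambda_V(y)$. Both excesses stay at most $\ell$, so $|T|,|T'|\le\ell$ by (1). Given the history, $(x,y)$ is uniform on $U'\times V'$.

Track the quantity
$$\Phi=|((T\cup T')\cap S_x\cap S_y)\setminus\Lambda|.$$
It is zero after Bob's initial step. Consider a step in which Alice replaces $T$ by $T^+$, and condition on the history and on $x$. The new value of $\Phi$ is
$$|(T'\cap S_x)\setminus\Lambda|+|(T^+\setminus T')\cap S_y|.$$
The first term is fixed by the conditioning and is at most the old value of $\Phi$. Since Bob's state is settled, the second term satisfies
$$\mathbb E_y\,4^{|(T^+\setminus T')\cap S_y|}=\sum_{E\subseteq T^+\setminus T'}3^{|E|}\Pr[E\subseteq S_y]\le(1+3\tau)^\ell .$$
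So the step multiplies $\mathbb E\,4^\Phi$ by at most $(1+3\tau)^\ell$.

Bob's later steps are handled in the same way. Condition on $y$, separate the fixed term $|(T\cap S_y)\setminus\Lambda|$, and use that Alice's state is settled.

After at most $K+1$ steps we have $\mathbb E\,4^\Phi\le e^\zeta\le1+2\zeta$. Therefore
$$\Pr[\Phi\ge j]\le\frac{2\zeta}{4^j-1}\le3\zeta4^{-j}.$$
At the end of a run that does not abort, each $z\in O$ lies in $S_x$ for all $x\in U'$. Alice's state is settled and $\tau<1$, so $O\subseteq T$. Hence $|O\setminus\Lambda|\le\Phi$. ∎

### 5.2 Regular pieces

For the rest of Section 5, assume the hypotheses of Theorem 6 and set
$$t=4d^3,\qquad\kappa=d^{-4},\qquad\sigma=2^{-d^7},\qquad r=d^{26},\qquad M=d^{31}.$$
Lemma 8 then applies with $K=d^{35}$. For this choice, $3\zeta\le1/d$ and $(2K+2)2^{-r}\le2^{-r/2}$.

**Definition 9.** A *configuration* consists of sets $W\subseteq\mathcal W$, $X\subseteq\mathcal X$, $Y\subseteq\mathcal Y$ and graphs $B\subseteq W\times X$, $C\subseteq W\times Y$. It *contains* the triples with $(w,x)\in B$ and $(w,y)\in C$. Its *volume* is $\mu(W\times X\times Y)$.

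It is a *regular piece* if its volume is at least $2^{-d^{25}}$ and, for some $\beta,\gamma\in[2^{-d},1]$, the functions $g=1_B/\beta$ and $h=1_C/\gamma$ satisfy the following.

* **(R1)** For all $f:W\to[0,1]$ and $\varphi:X\to[0,1]$,
$$\mathbb E[g(w,x)f(w)\varphi(x)]\le(1+\kappa)\,\mathbb Ef\,\mathbb E\varphi+\sigma.$$
The same holds for $h$ on $W\times Y$.
* **(R2)** For every $x\in X$, $\mathbb E_wg(w,x)\ge1-\kappa$. For every $y\in Y$, $|\mathbb E_wh(w,y)-1|\le\kappa$.

By bilinearity, it suffices to check (R1) for indicator functions. Write $B(x),C(y)\subseteq W$ for neighborhoods, and put
$$\rho(x,y)=\mathbb E_w[g(w,x)h(w,y)].$$
The next lemma is the positivity argument of [KM23, KLM24].

**Lemma 10 (Mixing).** *In a regular piece, $\rho(x,y)\ge1-122\kappa$ for all but a $2^{-d}$ fraction of $X\times Y$.*

*Proof.* Let $u_x$ and $v_y$ be $g(\cdot,x)$ and $h(\cdot,y)$, rescaled to have mean one. They are bounded by $2^{d+1}$. Inner products below are expectations over $W$.

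For independent $x,x'$, put $H=\langle u_x,u_{x'}\rangle-1$. All moments of $H$ are nonnegative, because
$$\mathbb EH^i=\|\mathbb E_x(u_x-1)^{\otimes i}\|^2.$$

Fix $x'$ and let $f=1_{B(x')}$, so that $\mathbb Ef\ge2^{-d-1}$. By (R1), the fraction of $x$ with $\mathbb E_w[gf]>(1+2\kappa)\mathbb Ef$ is at most $2^{d+1}\sigma/\kappa\le2^{-d^7/2}$. For every other $x$, (R2) gives $1+H\le1+4\kappa$. In all cases $0\le1+H\le2^{d+1}$.

Taking $J=d/\kappa=d^5$, we obtain
$$\kappa^{-d}\,\mathbb EH^d\le\binom Jd\mathbb EH^d\le\mathbb E(1+H)^J\le e^{4d}+1\le60^d .$$
The same argument applies to the functions $v_y$. By Cauchy–Schwarz,
$$\mathbb E_{x,y}(\langle u_x,v_y\rangle-1)^d=\big\langle\mathbb E_x(u_x-1)^{\otimes d},\ \mathbb E_y(v_y-1)^{\otimes d}\big\rangle\le(60\kappa)^d .$$
Since $d$ is even, $\langle u_x,v_y\rangle\ge1-120\kappa$ except with probability $2^{-d}$. Finally, $\rho\ge(1-\kappa)^2\langle u_x,v_y\rangle$. ∎

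We now construct regular pieces, following the scheme of [AFKLM24]. The *area* of a rectangle is its relative measure in the ambient rectangle.

**Lemma 11 (Peeling).** *Let $0<\eta<1$. The edges of a bipartite graph can be partitioned into a remainder of density at most $2^{-d}$ and at most $2^{d+d/\eta}$ parts $G_i\subseteq U_i\times V_i$ such that:*

1. *Each $U_i\times V_i$ has area at least $2^{-d/\eta}$, and these areas sum to at most $d$.*
2. *Each $G_i$ has density at least $2^{-d}$ in $U_i\times V_i$.*
3. *Every vertex of $U_i\cup V_i$ has degree in $G_i$ at least $1-\eta$ times the average on its side.*
4. *For $0<b\le1/\eta$, a subrectangle of $U_i\times V_i$ with relative area $a$ contains at most a $(1+\eta b)a+2^{1-b}$ fraction of $G_i$.*

*Proof.* Suppose the remaining graph has density $p_i>2^{-d}$. Choose a nonempty rectangle that maximizes
$$\frac{\text{measure of the remaining edges inside it}}{(\text{area})^{1-\eta}},$$
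and remove those edges as $G_i$.

The maximum is at least $p_i$. So the chosen rectangle has density at least $p_i$ and area at least $2^{-d/\eta}$. This also bounds the number of parts. The area is at most $(p_i-p_{i+1})/p_i$. Bound the last such term by $1$ and the others by $\ln(p_i/p_{i+1})$. The sum is at most $1+d\ln2\le d$.

By maximality, a subrectangle of relative area $a$ contains at most an $a^{1-\eta}$ fraction of $G_i$. Item 4 follows by separating the cases $a\ge2^{-b}$ and $a<2^{-b}$. For item 3, delete one vertex and use $(1-u)^{1-\eta}\le1-(1-\eta)u$. ∎

**Lemma 12 (Decomposition).** *Let $B_0\subseteq\mathcal W\times\mathcal X$ and $C_0\subseteq\mathcal W\times\mathcal Y$. Alice and Bob have a protocol of cost at most $2d^{24}$ that either names a regular piece or gives up, with these properties:*

1. *A piece is named on exactly the triples it contains. All these triples satisfy $(w,x)\in B_0$ and $(w,y)\in C_0$.*
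2. *The volumes of the pieces sum to at most $2d^2$.*
3. *The triples that satisfy both constraints but on which the protocol gives up have measure at most $3d2^{-d}$.*

*Proof.* Start from $(\mathcal W,\mathcal X,\mathcal Y,B_0,C_0)$. A round on a configuration $(W,X,Y,B,C)$ has three steps.

1. Peel $C$ with $\eta=d^{-22}$. Bob names the part $C'\subseteq W_1\times Y_1$ containing $(w,y)$. Let $\gamma$ be its density and put $h=1_{C'}/\gamma$.
2. Peel $B\cap(W_1\times X)$ with $\eta=d^{-12}$. Alice names the part $B'\subseteq W_2\times X_2$ containing $(w,x)$. Let $\beta$ be its density.
3. Put $\xi(y)=\mathbb E_{w\in W_2}h(w,y)$. Bob says whether $y$ is *good*, meaning that $|\xi(y)-1|\le\kappa$.

The players give up if an edge lies in no part. Otherwise they restrict $B'$ and $C'$ to $W_2$, $X_2$, and the good or bad portion of $Y_1$, whichever contains $y$. In the good case they name this configuration. In the bad case they start another round on it, and they give up after $d$ rounds. Each round costs at most $2d^{23}$ bits. Item 1 follows by induction.

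*Few values of $y$ are bad.* The relative measure of $W_2$ in $W_1$ is at least $2^{-d^{13}}$. Apply Lemma 11(4) to $C'$ with $b=d^{14}$. For a rectangle of relative area $a$ in $W_2\times Y_1$, it gives
$$\mathbb E_{W_2\times Y_1}[h\cdot1_{\text{rectangle}}]\le(1+d^{-8})a+2^{1-d^{14}+d^{13}}.\tag{3}$$
Taking the rectangle $W_2\times\{\xi>1\}$ shows that $\mathbb E(\xi-1)_+\le d^{-8}+\sigma$. Lemma 11(3) gives $\mathbb E\xi\ge1-d^{-22}$. Hence $\mathbb E|\xi-1|\le3d^{-8}$, and at most a $3d^{-4}$ fraction of $Y_1$ is bad.

*Good configurations are regular.* Restricting to the good portion at most doubles the additive term in (3). This proves (R1) for $h$. Lemma 11(4) with $b=2d^7$ proves (R1) for $g=1_{B'}/\beta$. Property (R2) follows from Lemma 11(3) and the definition of good.

*Volumes.* The two peelings increase total volume by a factor of at most $d^2$. The bad configurations produced in a round therefore have at most half the volume of their parent. So all configurations on which a round starts have total volume at most $2$, which proves item 2.

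The remainders of the peelings lose measure at most $2(d+1)2^{-d}$. The configurations left after $d$ rounds have total volume at most $2^{-d}$. Finally, let the players give up on any piece of volume below $2^{-d^{25}}$. There are at most $2^{2d^{24}}$ pieces, so this loses at most another $2^{-d}$. Item 3 follows. ∎

### 5.3 Short lists on a regular piece

A *Carol-free protocol* is a protocol between Alice and Bob whose output $z(w,x,y)$ is always either $\bot$ or an element of $S_w\cap S_x\cap S_y$. The output is determined by $w$ and the transcript. For each fixed $w$, it is a sound two-party protocol.

**Lemma 13 (Short lists).** *For every regular piece there are lists $L(w,y)\subseteq Z$, indexed by $(w,y)\in C$ and of size at most $3d^{29}$, with the following property.*

*Fix any Carol-free protocol of cost at most $2M$. Say that $w$ is missed for $(x,y)$ if $z(w,x,y)\notin L(w,y)\cup\{\bot\}$. For all but a $2^{1-d}$ fraction of the pairs $(x,y)\in X\times Y$, at most a $d^{-2}$ fraction of $B(x)\cap C(y)$ is missed.*

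*Proof.* For $\mathbf w=(w_1,\dots,w_t)\in W^t$, define
$$U_{\mathbf w}=\{x:(w_i,x)\in B\text{ for all }i\},\qquad V_{\mathbf w}=\{y:(w_i,y)\in C\text{ for all }i\}.$$
The lists are
$$L(w_1,y)=\Lambda_{C(y)}(w_1)\ \cup\ \Big\{z:\Pr_{w_2,\dots,w_t\in C(y)}\big[z\in\Lambda_{V_{\mathbf w}}(y)\big]>d^{-3}\Big\}.$$
They do not depend on the protocol. Their size is at most $2r+2rd^3\le3d^{29}$.

Let $A$ be the set of pairs for which $\rho(x,y)\ge1-122\kappa$ and more than a $d^{-2}$ fraction of $B(x)\cap C(y)$ is missed. By Lemma 10, it suffices to show that $A$ has density at most $2^{-d}$ in $X\times Y$. Suppose it does not.

**A measure on repeated inputs.** Define a measure $Q$ on $X\times Y\times W^t$ by
$$Q(\mathcal E)=\mathbb E\Big[1_{\mathcal E}\prod_{i=1}^tg(w_i,x)h(w_i,y)\Big].$$
Given $(x,y)$, it makes the $w_i$ independent and uniform in $B(x)\cap C(y)$. Given $\mathbf w$, it is uniform on the rectangle $U_{\mathbf w}\times V_{\mathbf w}$.

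On $A$ we have $\rho^t,\rho^{t-1}\ge1/2$. Consequently,
$$Q(A)=\mathbb E[1_A\rho^t]>2^{-d-1},\qquad\mathbb E[1_A\rho]\le2Q(A).\tag{4}$$

For $j\le t$ and functions $f:W^j\to[0,1]$ and $\varphi:X\to[0,1]$, we have
$$\mathbb E\Big[f(w_1,\dots,w_j)\varphi(x)\prod_{i=1}^jg(w_i,x)\Big]\le(1+\kappa)^j\,\mathbb Ef\,\mathbb E\varphi+\sigma_1,\tag{5}$$
where $\sigma_1=2t\,2^{dt}\sigma$. To prove this, remove the factors $g(w_i,x)$ one at a time using (R1). Once the other coordinates are fixed, the remaining factors form a function of $w_i$ bounded by $1$ times a function of $x$ bounded by $2^{dt}$.

Applying (5) with $f=1_{C(y)^t}$ and using (R2) shows that the total mass of $Q$ is at most
$$(1+\kappa)^{2t}+2^{dt}\sigma_1\le2.$$

Write $z_i=z(w_i,x,y)$, and let $\Pr_A$ denote $Q$ conditioned on $A$.

**Claim.** *For each $(y,w_1,z)$, let $\mathcal E_{y,w_1,z}\subseteq C(y)^{t-1}$ have relative density at most $\theta$. Then*
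$$\Pr_A\big[z_1\ne\bot\text{ and }(w_2,\dots,w_t)\in\mathcal E_{y,w_1,z_1}\big]\le4\theta+2^{-d}.$$

To prove the claim, fix $(y,w_1,z)$. Apply (5) to the variables $w_2,\dots,w_t$, with $f$ the indicator of $\mathcal E_{y,w_1,z}$ and
$$\varphi(x)=1\big[(x,y)\in A,\ (w_1,x)\in B,\ z(w_1,x,y)=z\big].$$
By (R2), $\mathbb Ef\le\theta((1+\kappa)\gamma)^{t-1}$. Multiply the resulting inequality by $\beta^{-1}h(w_1,y)\gamma^{-(t-1)}$, sum over $z$, and average over $(y,w_1)$. The $Q$-mass of the event, intersected with $A$, is at most
$$(1+\kappa)^{2t}\,\theta\,\mathbb E[1_A\rho]+|Z|\,2^{d(t+1)}\sigma_1\le2\theta\,\mathbb E[1_A\rho]+2^{-d^6}.$$
Dividing by $Q(A)$ and using (4) proves the claim.

**Many new elements are found.** Call an index $i$ *productive* if all three of the following hold:

* $w_i$ is missed;
* $z_i\notin\Lambda_{V_{\mathbf w}}(y)$;
* $z_i\ne z_j$ for every $j\ne i$.

The first condition holds with probability greater than $d^{-2}$ under $\Pr_A$. We bound the probability that it holds while another condition fails. Both $\Pr_A$ and $V_{\mathbf w}$ are symmetric in the indices.

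For the second condition, let $\mathcal E_{y,w_1,z}$ be the event $z\in\Lambda_{V_{\mathbf w}}(y)$ when $z\notin L(w_1,y)$, and the empty event otherwise. By the definition of $L$, the claim applies with $\theta=d^{-3}$. This costs at most $4d^{-3}+2^{-d}$.

For the third condition, suppose that $w_i$ is missed and $z_i=z_1$, where $i\ne1$. Then
$$z_1\in S_{w_i}\setminus\Lambda_{C(y)}(w_i).$$
We have $\mu(C(y))\ge2^{-d^{25}-d-1}\ge2^{-r}$. So by (2), the claim applies to this event with $\theta=\tau+2^{-r}$. By symmetry and a union bound, this costs each index at most $t(4\tau+4\cdot2^{-r}+2^{-d})$.

Each index is therefore productive with probability at least $d^{-2}/2$. It follows that, with probability at least $d^{-2}/4$, there are at least $td^{-2}/4=d$ productive indices. By (4),
$$Q(\text{at least }d\text{ productive indices})\ge d^{-2}2^{-d-3}.\tag{6}$$

**This contradicts the two-party bound.** Fix $\mathbf w$ and run the protocol for $w_1,\dots,w_t$ in turn. The result is a sound two-party protocol of cost at most $2Mt\le d^{35}$. Productive indices give distinct outputs outside $\Lambda_{V_{\mathbf w}}(y)$.

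By Lemma 8, the pairs in $U_{\mathbf w}\times V_{\mathbf w}$ with at least $d$ productive indices have measure at most
$$4^{-d}\mu(U_{\mathbf w}\times V_{\mathbf w})+2^{-r/2}.$$
Multiply by $(\beta\gamma)^{-t}/\mu(X\times Y)$ and average over $\mathbf w$. Since $Q$ has total mass at most $2$, we obtain
$$Q(\text{at least }d\text{ productive indices})\le2\cdot4^{-d}+2^{2dt+d^{25}-r/2}\le3\cdot4^{-d}.$$
For large $d$, this contradicts (6). ∎

### 5.4 From general protocols to Carol-free protocols

For a set $R$ of inputs, define
$$\operatorname{val}_b(R)=\max\ \mu\{(w,x,y)\in R:z(w,x,y)\ne\bot\},$$
where the maximum is over Carol-free protocols of cost at most $b$.

**Lemma 14 (Doubling does not help).** *For every cylinder intersection $R$,*
$$\operatorname{val}_{2M}(R)\le\operatorname{val}_M(R)+d^{-2}\mu(R)+5d^22^{-d}.$$

*Proof.* Let $A_0,B_0,C_0$ be the faces of $R$. Alice and Bob run the protocol of Lemma 12 for $B_0$ and $C_0$. If it names a piece, Bob sends $L(w,y)$. They check each listed element and output the first valid solution. In all other cases they output $\bot$. This is a Carol-free protocol of cost $O(d^{30})\le M$.

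Consider an input in $R$ on which a given protocol of cost $2M$ succeeds and this short protocol fails. There are three cases.

* The decomposition gives up. Such inputs have measure at most $3d2^{-d}$.
* The input lies in a piece, and $(x,y)$ is one of the exceptional pairs of Lemma 13. Such inputs have measure at most $2^{1-d}\cdot2d^2$.
* The input lies in a piece, $(x,y)\in A_0$ is not exceptional, and $w$ is missed.

In the last case, every $w\in B(x)\cap C(y)$ gives a triple in $R$, and at most a $d^{-2}$ fraction of these values are missed. Different pieces contain disjoint sets of triples. So this case contributes at most $d^{-2}\mu(R)$. ∎

*Proof of Theorem 6.* Fix a deterministic NOF protocol of cost at most $d/2$. Let $R_v$ be the set of inputs reaching node $v$.

Suppose $v$ has children $v_0$ and $v_1$. Run optimal cost-$M$ protocols for $R_{v_0}$ and $R_{v_1}$ in turn, and output any solution found. Since the two sets are disjoint, Lemma 14 gives
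$$\operatorname{val}_M(R_{v_0})+\operatorname{val}_M(R_{v_1})\le\operatorname{val}_{2M}(R_v)\le\operatorname{val}_M(R_v)+d^{-2}\mu(R_v)+5d^22^{-d}.$$
This holds whichever player speaks at $v$.

At a leaf, Alice and Bob can check the leaf's output with two bits. The success probability is thus at most the sum of $\operatorname{val}_M(R_v)$ over the leaves.

At the root, fix $w$ and apply Lemma 8 to $\mathcal X\times\mathcal Y$ with $j=1$. Since $\Lambda_{\mathcal Y}$ is empty, the value at the root is at most $1/d$.

There are at most $2^{d/2}$ internal nodes, and their measures sum to at most $d/2$. Summing the displayed inequality over these nodes bounds the success probability by
$$\frac1d+\frac1{2d}+5d^22^{-d/2}\le\frac2d.\qquad\blacksquare$$

## 6 Proof of the main result

A solution has $O(k\log q)$ bits and is verified with at most $q$ table lookups. Since $q=\operatorname{poly}(n)$ and $\log N=\Theta(n\log n)$, item 1 of Theorem 1 holds. Theorem 5 gives totality and item 2.

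For item 3, let $d$ be the largest even integer at most $N^{1/200}$. For large $n$, Lemma 4 gives
$$m\ge N^{1/2}\ge d^{100},\qquad\delta=2^{-n^2/5}\le d^{-100}.$$
Also $|Z|\le2^d$. Theorem 6 applies. Its bounds suffice, since $N^{1/250}+\operatorname{polylog}N\le d/2$ and $2/d\le N^{-1/250}$.

For item 4, the party holding two inputs uses the intersection of their two sets. This system is also $(\delta,m)$-spread. Announcing and checking the output makes the protocol sound, at total cost $K\le2N^{1-\varepsilon}$.

Apply Lemma 8 to the whole input rectangle, with $j=1$ and $r=\lceil3\log N\rceil$. Its hypotheses hold because $m\ge N^{1-2\varepsilon/3}$ and $\delta=N^{-\omega(1)}$. The success probability is at most $\zeta+(2K+2)N^{-3}\le1/N$. ∎

## 7 Future directions

**More players.** The induction in Section 5.4 makes sense for any number of players. Lemma 13, however, relies on two-party rectangles and on mixing for graphs. Does Theorem 6 hold for four or more players?

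**Logarithmic messages.** Our protocol uses a large power of $\log N$ qubits. Can a TFNP problem have an $O(\log N)$-qubit SMP protocol without entanglement and still require $N^{\Omega(1)}$ bits of interactive classical communication?

**The exponent.** The two-party bound is nearly linear, while the NOF exponent is small. What is the randomized NOF complexity of TriNC?

## Appendix A Correctness of the quantum SMP protocol for TriNC

*Proof of Theorem 5.* Fix any input. Write
$$|\phi_\alpha\rangle=|\Sigma|^{-1/2}\sum_{u\in\Sigma}F_\alpha(u)|u\rangle,\qquad F(u)=\prod_{\alpha\in I}F_\alpha(u_\alpha)\quad(u\in\Sigma^I).$$
Then $\mathbb E|F|^2=1$, and $F$ vanishes on every word containing a forbidden symbol.

Expand $F=\sum_e\widehat F(e)\chi_e$, where $\chi_e(u)=\exp(2\pi i\langle e,u\rangle/q)$. The *weight* of $e\in\Sigma^I$ is its number of nonzero symbols. Let $G$ be the part of this expansion with weight at most $s$.

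**The truncation is accurate.** Put $p=2n^2/q$. Then
$$\widehat F_\alpha(0)=\mathbb E_a\sqrt{1-|J_{H_\alpha(a)}|/q}\ge\sqrt{1-p}.$$
Under the distribution $|\widehat F(e)|^2$, the symbols of $e$ are therefore independent, and each is nonzero with probability at most $p$. Hence
$$\mathbb E|F-G|^2\le\binom qsp^s\le\Big(\frac{3qp}{s}\Big)^s=2^{-s}.$$

**The referee's measurement.** Let $|\chi_e\rangle$ be the normalized character state. The referee projects onto the span of those $|\chi_e\rangle$ with weight at most $s$. This fails with probability at most $2^{-s}$. It then applies
$$|\chi_e\rangle\longmapsto|Z|^{-1/2}\sum_{f\in Z}\chi_e(c(f))\,|f\rangle$$
and measures. This map is an isometry on that span. Indeed, the difference of two distinct such vectors $e$ has weight at most $2s$, so Lemma 4(1) makes their images orthogonal. The referee outputs $f$ with probability $|G(c(f))|^2/|Z|$.

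**Invalid outputs are rare.** Let $v(u)\le q$ count the forbidden symbols of $u$. The function $|G|^2v$ is a sum of functions that each depend on at most $2s+1$ symbols. By Lemma 4(1) and the identity $Fv=0$,
$$\Pr[\text{invalid output}]\le\mathbb E_f\big[(|G|^2v)(c(f))\big]=\mathbb E_u[|G|^2v]=\mathbb E_u[|F-G|^2v]\le q2^{-s}.$$
The total error is at most $(q+1)2^{-s}$. ∎

**Efficiency.** A sender prepares $|\phi_\alpha\rangle$ by computing and then uncomputing one table entry. The referee uses Fourier transforms and a reversible map from $e$ to its syndrome $(\langle e,c(Y^j)\rangle)_{j<k}$.

To erase $e$, the referee recovers it from the syndrome using the formal identity
$$\sum_{j\ge0}\langle e,c(Y^j)\rangle\,Y^{-j-1}=\sum_{\alpha\in I}\sum_{i=0}^n\frac{i!\,e_{\alpha,i}}{(Y-\alpha)^{i+1}}.$$
The denominator on the right has degree at most $s(n+1)<k/2$. The Berlekamp–Massey algorithm therefore recovers this rational function from the syndrome, and partial fractions then give $e$. All these operations can be implemented to error $N^{-2}$ with $\operatorname{poly}(n)$ gates.
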